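\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[subsection]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\calG}{\mathcal G}
\newcommand{\calS}{\mathcal S}
\newcommand{\calN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Witten deformation along a non-gradient field]
{Witten deformation along a non-gradient vector field\\ and the barcodes of subsolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a gradient-like vector field on a closed Riemannian manifold and let
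$P_t=t^{-1}\Delta-L_X$ act on differential forms. If $X$ is a gradient, $P_t$ is a
Witten Laplacian, and the exponential rates of its small eigenvalues as
$t\to+\infty$ are the lengths of the bars in the barcode of the potential. We
determine these rates in all degrees for almost every $X$, when there is no
potential. The sum of the $k$ smallest rates is the supremum, over the subsolutions
$\phi$ of the equation $|d\phi|^2+X\phi=0$, of the total length of the $k$ shortest
bars of $\phi$. The limit is taken outside a set of values of $t$ of finite measure.
For Morse--Smale fields we express the rates through the minors of the Thom--Smale
differential and the Freidlin--Wentzell quasi-potential. We also obtain the leading
term of the torsion of the small complex.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $f$ be a Morse function on a closed Riemannian manifold. The Witten deformation
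\cite{Wi} multiplies the metric on differential forms by $e^{-2tf}$. The resulting
Laplacian is
\begin{equation}\label{E:wit}
 \Delta-tL_X,\qquad X=-2\nabla f,
\end{equation}
where $L_X$ is the Lie derivative. Finitely many of its eigenvalues are exponentially
small as $t\to+\infty$ \cite{HeS}. Their rates of decay are not local quantities.

Braverman \cite{Br} studied the corresponding deformation of the Thom--Smale complex.
When the critical values of $f$ are rational, he expressed the exponential rate of its
torsion through the spectral sequence of the filtration by $f$, and he asked for a
formula without this assumption. Le Peutrec, Nier and Viterbo \cite{LNV1,LNV2} later
found the rate of each small eigenvalue of \eqref{E:wit}. It is twice the length of a
bar in the barcode of $f$, that is, in the normal form of Barannikov \cite{Ba}.

The operator $\Delta-tL_X$ makes sense, and commutes with $d$, for every vector field
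$X$. On functions it governs the small random perturbations of the flow of $X$, and the
rates are given by the theory of Freidlin and Wentzell \cite[Chapter 6]{FW}. Finer
results in degree $0$ are proved in \cite{LM,BLM} when there is an invariant Gibbs
measure, and in \cite{EK} for a non-Gibbsian double well. See \cite{BK} for a relation
between the stationary flux and persistence, and \cite{DR} for the rest of the
low-lying spectrum in the gradient case.

On forms of higher degree two tools are lost. There is no positivity, on which the
theory of Freidlin and Wentzell rests. There is also no potential, hence no
self-adjointness and no filtration. Non-reversible dynamics is among the open
directions listed in \cite{LNV2}.

In this paper we find the rates in all degrees for almost every gradient-like field.
No closeness to a gradient is assumed. The potential is replaced by a convex set of
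functions, and the rates are obtained by maximizing lengths of bars over this set.

\subsection{Assumptions on $M$ and $X$}
Let $M$ be a closed connected oriented Riemannian manifold of dimension $n\ge2$. Forms
have complex coefficients. A smooth vector field $X$ is \emph{gradient-like} if
\begin{enumerate}
\item its zeros are hyperbolic;
\item $Xf\le-c|X|^2$ for some smooth function $f$ and some $c>0$.
\end{enumerate}
These fields form an open set $\calG$. It contains the gradients of Morse functions and
all Morse--Smale fields without closed orbits \cite{Me}.

Let $B$ be the set of zeros of $X$ and let $B_p$ be the set of zeros whose unstable
manifold has dimension $p$. Set $m=\#B$ and define integers $r_p$ by
\[
 \#B_p=\dim H^p(M)+r_p+r_{p-1},\qquad r_{-1}=0 .
\]

\subsection{The small complex}
Set
\begin{equation}\label{E:P}
 P=P_t=t^{-1}\Delta-L_X=d\delta+\delta d,\qquad \delta=t^{-1}d^*-\iota_X .
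\end{equation}
Let $\Pi$ be the spectral projection of $P$ for a sufficiently small fixed disc centered
at $0$, and let $E^\bullet$ be its image. We shall see in Section \ref{S:small} that,
for large $t$,
\[
 \dim E^p=\#B_p,\qquad H^\bullet(E,d)=H^\bullet(M),\qquad \dim dE^p=r_p .
\]
Let $\lambda^p_1(t),\dots,\lambda^p_{r_p}(t)$ be the eigenvalues of $P$ on $dE^p$,
repeated according to algebraic multiplicity and ordered by decreasing modulus. The
spectrum of $P$ on $E^p$ consists of the $\lambda^p_i$, the $\lambda^{p-1}_i$ and
$\dim H^p(M)$ zeros.

\subsection{Subsolutions and their barcodes}
For $\xi\in T^*M$, set
\[
 H(\xi)=|\xi|^2+\xi(X).
\]
A \emph{subsolution} is a Lipschitz function $\phi$ with $H(d\phi)\le0$ almost
everywhere. Let $\calS$ be the set of smooth functions such that $H(d\phi)\le-c|X|^2$
for some $c>0$. It is uniformly dense in the set of subsolutions. Its elements are Morse
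functions whose set of critical points of index $p$ is $B_p$ (Lemma \ref{L:sub}).

Hence, for $\phi\in\calS$, the persistence module $H_p(\{\phi<s\};\RR)$ has $r_p$ finite
bars. Denote their lengths by $\ell^p_1(\phi)\le\dots\le\ell^p_{r_p}(\phi)$ and set
\begin{equation}\label{E:W}
 W^p_k=\sup_{\phi\in\calS}\big(\ell^p_1(\phi)+\dots+\ell^p_k(\phi)\big),
 \qquad 0\le k\le r_p .
\end{equation}
These numbers are finite, since subsolutions satisfy $|d\phi|\le|X|$.

\begin{Prop}\label{P:upper}
For every $X\in\calG$ and all $p,k$,
\[
 \limsup_{t\to+\infty}\ \frac1t\log|\lambda^p_1(t)\cdots\lambda^p_k(t)|\le-W^p_k .
\]
\end{Prop}
Proposition \ref{P:upper} is proved in Section \ref{S:bar}.

\subsection{Almost every vector field}\label{SS:ae}
Fix finitely many charts with values in $(-\pi,\pi)^n$ and compactly supported cutoff
functions $\chi_\alpha$ in them, such that the interiors $U_\alpha$ of the sets
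$\{\chi_\alpha=1\}$ cover $M$. Let $Y_1,Y_2,\dots$ be the vector fields
\[
 \chi_\alpha\cos(\nu\cdot q)\,\p_l,\qquad \chi_\alpha\sin(\nu\cdot q)\,\p_l,
 \qquad \nu\in\mathbb Z^n,
\]
listed in order of increasing $|\nu|$. Let $\mu$ be the law of the smooth vector field
\[
 \sum_j\omega_j\,e^{-(\log j)^2}\,Y_j ,
\]
where the $\omega_j$ are independent and uniform on $[-1,1]$. A property holds for
\emph{almost every} $X\in\calG$ if, for every smooth $X_0$, it holds for $X_0+Y$ for
$\mu$-almost all $Y$ with $X_0+Y\in\calG$. Such a property is prevalent in the sense of
\cite{HSY}. In particular, it holds on a $C^\infty$-dense subset of $\calG$.

We can now state the main theorem.

\begin{Thm}\label{T:main}
For almost every $X\in\calG$ there is a set $\calN\subset(0,\infty)$ of finite Lebesgue
measure such that, for all $p$ and all $1\le k\le r_p$,
\begin{equation}\label{E:main}
 \lim_{t\to+\infty,\ t\notin\calN}\ -\frac1t\log|\lambda^p_k(t)|=W^p_k-W^p_{k-1}.
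\end{equation}
In particular, for large $t\notin\calN$ the generalized kernel of $P_t$ is isomorphic to
$H^\bullet(M)$.
\end{Thm}

\begin{Rem}\label{R:grad}
Let $X=-\nabla f$. Then $\theta f\in\calS$ for $0<\theta<1$. Proposition \ref{P:upper}
and the theorem of \cite{LNV2} recalled in Section \ref{SS:LNV} show that
$W^p_k=\ell^p_1(f)+\dots+\ell^p_k(f)$. Thus \eqref{E:main} reduces to the known law.
\end{Rem}

\begin{Rem}
On forms, different tunnelling paths can contribute with opposite signs. The two
exceptional sets in Theorem \ref{T:main} serve to exclude cancellations between them. We
make no claim about \eqref{E:main} for an individual non-gradient field, nor about the
subexponential factors.
\end{Rem}

\subsection{The case where $X$ is Morse--Smale}
The quasi-potential of Freidlin and Wentzell is
\[
 V(y,x)=\inf_\gamma\ \frac12\int\big(|X||\dot\gamma|-\langle X,\dot\gamma\rangle\big),
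\]
where $\gamma$ runs over the paths from $y$ to $x$. Suppose that $X$ satisfies the Smale
transversality condition, and let $\p$ be the Thom--Smale differential over $\RR$. For
$I\subset B_{p+1}$ and $J\subset B_p$, let $\p_{IJ}$ be the corresponding submatrix. Set
\[
 A^p_k=\min\ \sum_{i=1}^kV(y_i,x_i),
\]
where the minimum is over all enumerated $k$-element sets $I=\{x_1,\dots,x_k\}$ and
$J=\{y_1,\dots,y_k\}$ with $\det\p_{IJ}\ne0$.

\begin{Prop}\label{P:MS}
If $X\in\calG$ is Morse--Smale, then $k\mapsto W^p_k$ is the greatest convex minorant of
$k\mapsto A^p_k$.
\end{Prop}
So the rates \eqref{E:main} are the slopes of the Newton polygon of the points
$(k,A^p_k)$. The nonzero minors of $\p$ play the role of the spanning forests of
\cite{FW}. Proposition \ref{P:MS} is proved in Section \ref{S:bar}.

\subsection{The torsion}
Define the torsion of the small complex by
\[
 \log\rho(t)=\frac12\sum_p(-1)^pp\,\log|{\det}'(P_t|E^p)|,
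\]
where ${\det}'$ is the product of the nonzero eigenvalues. Summing \eqref{E:main}, we
obtain

\begin{Cor}
For almost every $X\in\calG$, as $t\to+\infty$ outside $\calN$,
\[
 \log\rho(t)=\beta t+o(t),\qquad \beta=\frac12\sum_p(-1)^pW^p_{r_p}.
\]
If $X$ is Morse--Smale, $W^p_{r_p}$ may be replaced by $A^p_{r_p}$.
\end{Cor}
For $X=-2\nabla f$, the expression for $\beta$ is the alternating sum of the lengths of
the finite bars of $f$. This is the linear coefficient of the Milnor torsion which is
computed in \cite{Br} for rational critical values.

\subsection{The method of the proof}
For $\phi\in\calS$, set $\|w\|_\phi=\|e^{-t\phi}w\|_{L^2}$. In this norm $\Pi\delta\Pi$
is bounded, while the singular values of $d$ on $E^\bullet$ are given by the barcode of
$\phi$. This yields Proposition \ref{P:upper}. To reverse the inequality we must find a
good weight $\phi$.

Fix a rational $\kappa>0$ and an integer $1\le j_0\le m+1$, and set $z=j_0e^{-\kappa t}$.
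We say that $t$ is \emph{admissible} if the distance from $z$ to the spectrum of
$P_t|E^\bullet$ is at least $e^{-\kappa t}/2$. Given $\kappa$, every large $t$ is
admissible for some $j_0$. Fix $p$ with $r_p>0$ and set
\[
 R=d(P-z)^{-1}:\ \Omega^p(M)\to\Omega^{p+1}(M).
\]

\begin{Prop}\label{P:reduce}
For almost every $X\in\calG$ there is a set $\calN$ of finite measure with the following
property. For all $p,\kappa,j_0$ and $\eps>0$, and every sequence of admissible
$t\notin\calN$ tending to $+\infty$, there are a subsequence and a function
$\phi\in\calS$ such that
\[
 \|R\,\Pi\|_\phi\le e^{\eps t}.
\]
\end{Prop}

The weight is obtained from the kernel of $R$ itself. For almost every $X$, the
logarithmic derivatives of this kernel with respect to $X$ are subexponential (Section
\ref{S:gen}). But the derivative of $R$ in the direction $Y$ is $R\,\iota_YR$. We deduce
that the exponential rate of a column of the kernel is a subsolution (Section
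\ref{S:rate}), and that the rates satisfy a triangle inequality (Section \ref{S:tri}).
No tunnelling amplitude between zeros of $X$ has to be computed.

The use of random perturbations to bound non-self-adjoint determinants from below is
familiar from the work of Hager and Sj\"ostrand \cite{HaS}. The passage from logarithmic
limits to a Hamilton--Jacobi inequality is modelled on the scalar theory \cite{EI}. The
oscillating fields of Section \ref{S:tri} are suggested by the $\alpha$-effect of dynamo
theory.

\section{The small complex}\label{S:small}

In this section we adapt the harmonic approximation to the operator \eqref{E:P}. The
letters $C,c$ denote positive constants independent of $t$.

\begin{Lem}\label{L:sub}
The set $\calS$ is nonempty and uniformly dense in the set of subsolutions. Every
$\phi\in\calS$ is a Morse function whose set of critical points of index $p$ is $B_p$.
\end{Lem}
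\begin{proof}
Suppose that $X\phi\le-c|X|^2$. Then $d\phi\ne0$ off $B$. At $x\in B$ the linear term of
$X\phi$ must vanish, so $d\phi(x)=0$. The quadratic term shows that the Hessian of $\phi$
is a strict Lyapunov form for the linearization $X'(x)$. Hence it is nondegenerate, and
its index is the unstable dimension.

In particular $|df|\le C|X|$, so a small positive multiple $\phi_0$ of $f$ lies in
$\calS$. Let $h$ be a subsolution. Choose a smooth $g:\RR\to\RR$ close to the identity,
with $0\le g'\le1$, which is constant near each point of $h(B)$. Since $H$ is convex and
$H(0)=0$, the function $(1-\theta)\,g\circ h+\theta\phi_0$ satisfies
$H\le-c\theta|X|^2$ almost everywhere, for $0<\theta<1$. It is smooth near $B$.
Mollifying it away from $B$ and using convexity again, we get an element of $\calS$.
\end{proof}

\subsection{The energy inequality}\label{SS:energy}
Let $\phi$ be smooth and set $\tilde w=e^{-t\phi}w$. The Weitzenb\"ock formula and an
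integration by parts give
\begin{equation}\label{E:energy}
 \operatorname{Re}\langle Pw,w\rangle_\phi\ge t^{-1}\|\nabla\tilde w\|^2
 -t\int_MH(d\phi)|\tilde w|^2-C\|\tilde w\|^2 .
\end{equation}
Consequently, for $\phi\in\calS$,
\begin{equation}\label{E:delta}
 \|\delta w\|_\phi+t^{-1}\|\nabla w\|_\phi\le C(\|Pw\|_\phi+\|w\|_\phi).
\end{equation}

The operator $te^{-t\phi}Pe^{t\phi}$ has a fixed elliptic principal part, and its other
coefficients are polynomials in $t$. So every interior elliptic estimate for it, on balls
of radius at least $t^{-C}$, costs only a power of $t$. We shall use this without further
comment. The \emph{weighted kernel} of an operator $T$ is the kernel of
$e^{-t\phi}Te^{t\phi}$.

The transpose $P'$ of $P$ for the pairing $\int v\wedge w$ is the operator \eqref{E:P}
associated with $-X$. Replacing $X$ by $-X$ replaces $\calS$ by $-\calS$ and $B_p$ by
$B_{n-p}$. Thus all statements about $P$ have counterparts for $P'$. We write $\Pi'$ for
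the transpose of $\Pi$.

\begin{Prop}\label{P:harm}
Let $\rho_0>0$ be small enough and let $\phi\in\calS$. For large $t$:
\begin{enumerate}
\item $\|(P-\zeta)^{-1}\|_\phi\le C$ for $|\zeta|=\rho_0$;
\item the spectral projection $\Pi$ for $|\zeta|<\rho_0$ has rank $\#B_p$ in degree $p$;
\item for $w\in E^p$, the $\phi$-norm of $w$ outside the $t^{-1/4}$-neighborhood of $B_p$
is $o(1)\|w\|_\phi$, uniformly in $w$.
\end{enumerate}
For a suitable choice of $\phi$ depending on $X$, these statements are locally uniform
in $X$.
\end{Prop}
\begin{proof}
Near $x\in B$ use normal coordinates multiplied by $\sqrt t$. Then $e^{-t\phi}Pe^{t\phi}$
converges to
\[
 P_x=e^{-Q}\big(\Delta-L_{X'(x)y}\big)e^{Q}
\]
on forms on $\RR^n$, where $Q$ is the quadratic part of $\phi$. This operator is the sum
of a scalar quadratic operator and a constant matrix. The real part of the quadratic
symbol is positive definite, because $\phi\in\calS$.

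Let $\alpha_1,\dots,\alpha_n$ be the eigenvalues of $X'(x)$, and let $\mu_j=\pm\alpha_j$
have positive real part. Conjugation by $e^Q$ replaces the Hamilton matrix of the symbol
by a similar one, and before conjugation this matrix is block triangular. By
\cite[Theorem 3.5]{Sj}, the eigenvalues of the scalar operator, with algebraic
multiplicities, are therefore $\frac12\sum\alpha_j+\sum(\nu_j+\frac12)\mu_j$, where the
$\nu_j\ge0$ are integers. The eigenvalues of $P_x$ in degree $p$ are
\[
 \sum_j\nu_j\mu_j+\sum_{\operatorname{Re}\alpha_j>0}\alpha_j-\sum_{j\in J}\alpha_j,
 \qquad \#J=p .
\]
Such a number has positive real part, unless $\nu=0$ and $J$ is the set of unstable
indices, in which case it vanishes. Choose $\rho_0$ so that $\bigoplus_xP_x$ has no
nonzero eigenvalue in $|\zeta|\le\rho_0$.

Suppose that $w_t$ and $Pw_t$ are bounded in the $\phi$-norm. By \eqref{E:energy}, the
mass of $\tilde w_t$ at distance more than $L/\sqrt t$ from $B$ is $O(L^{-2})$, and the
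rescaled forms are bounded in $H^1$. So a subsequence converges strongly in
$\bigoplus_xL^2(\RR^n)$, to an element of the form domain of $\bigoplus_xP_x$.

If (1) failed, this would produce an eigenvector of $\bigoplus_xP_x$ with eigenvalue of
modulus $\rho_0$. (Recall that $P-\zeta$ has index $0$.) The same compactness shows that
the rescaled resolvents, and hence the projections $\Pi$, converge strongly to those of
$\bigoplus_xP_x$. It also shows that orthonormal systems in $E^p$ subconverge to
orthonormal systems in the kernel of $\bigoplus_xP_x$. This proves (2) and (3).

For a field close to $X$, compose $\phi$ with a diffeomorphism close to the identity
which matches the zeros. The inequality defining $\calS$ then holds with a uniform
constant. The argument above applies to convergent sequences of such fields and weights,
and gives the uniformity.
\end{proof}

\subsection{The reduced resolvent}
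For $|z|\le\rho_0/2$, the operator
\[
 G=G_z=(P-z)^{-1}(1-\Pi)
\]
is bounded uniformly in $t$ in each of the norms $\|\cdot\|_\phi$, $\phi\in\calS$. The
weighted kernel of $\Pi$ has polynomially bounded derivatives of all orders. Since
$(P-z)G=G(P-z)=1-\Pi$, so has the weighted kernel of $G$ at distance at least $1/t$ from
the diagonal.

Finally,
\begin{equation}\label{E:hom}
 1-\Pi=d(\delta G_0)+(\delta G_0)d .
\end{equation}
Hence $H^\bullet(E,d)=H^\bullet(M)$ and $\dim dE^p=r_p$.

\section{Barcodes and singular values}\label{S:bar}

In this section we prove Propositions \ref{P:upper} and \ref{P:MS}. We fix $p$, omit it
from the notation and write $r=r_p$.

\subsection{The self-adjoint case}\label{SS:LNV}
We use the following case of the main theorem of \cite{LNV2}. Let $\phi$ be a Morse
function, and consider the Laplacian of the de Rham complex for the norm
$\|\cdot\|_\phi$. Its nonzero exponentially small eigenvalues in degree $p$ correspond
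bijectively to the finite bars of $\phi$ of degrees $p$ and $p-1$. A bar of length $\ell$
gives an eigenvalue $e^{-2t(\ell+o(1))}$. By induction on $p$, the bars of degree $p$
account for the exact $(p+1)$-forms.

\begin{Lem}\label{L:sing}
Let $\phi\in\calS$, and let $\sigma_1\ge\dots\ge\sigma_r$ be the nonzero singular values
of $d:E^p\to E^{p+1}$ for $\|\cdot\|_\phi$. Then $\sigma_i=e^{-t(\ell_i(\phi)+o(1))}$.
\end{Lem}
\begin{proof}
For an exact form $w$, let $N(w)$ be the least $\phi$-norm of a primitive of $w$. The
first $r$ max-min values of $N(w)/\|w\|_\phi$ on $d\Omega^p(M)$ are the numbers
$e^{t(\ell_i+o(1))}$, by Section \ref{SS:LNV}. Since $\Pi$ is a bounded chain map, the
max-min values on $dE^p$ are the $\sigma_i^{-1}$, up to bounded factors. Clearly they do
not exceed those on $d\Omega^p(M)$.

Conversely, \eqref{E:hom} and \eqref{E:delta} give $N(w-\Pi w)\le C\|w\|_\phi$ for exact
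$w$. Suppose that $N(w)\ge L\|w\|_\phi$ on a subspace, with $L\ge2C$. Then $\Pi$ is
injective on this subspace, and $N(\Pi w)\ge cL\|\Pi w\|_\phi$ there. This gives the
opposite inequalities.
\end{proof}

\subsection{Proof of Proposition \ref{P:upper}}
On $dE^p$ we have
\begin{equation}\label{E:fact}
 P=d\circ\Pi\delta ,
\end{equation}
and $\Pi\delta$ is bounded on $E^{p+1}$ by \eqref{E:delta}. Taking $k$-th exterior powers,
we get $|\lambda_1\cdots\lambda_k|\le C\sigma_1\cdots\sigma_k$. Now apply Lemma
\ref{L:sing} and take the supremum over $\phi$. \qed

\subsection{Proof of Proposition \ref{P:MS}}
Set $S_k(\phi)=\ell_1(\phi)+\dots+\ell_k(\phi)$ and $\phi(I)=\sum_{x\in I}\phi(x)$. For
$\phi\in\calS$, the Thom--Smale complex of $X$, filtered by $\phi$, computes the homology
of the sublevel sets of $\phi$ \cite{Sa}. Hence
\begin{equation}\label{E:minor}
 S_k(\phi)=\min\{\phi(I)-\phi(J):\ \#I=\#J=k,\ \det\p_{IJ}\ne0\}.
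\end{equation}
Indeed, by the Cauchy--Binet formula the right-hand side is invariant under filtered
changes of basis, and the equality is clear in the normal form of \cite{Ba}.

A function $\phi$ on $B$ extends to a subsolution if and only if
$\phi(x)-\phi(y)\le V(y,x)$ for all $x,y\in B$. An extension is
$\min_y(\phi(y)+V(y,\cdot))$. Fix $s\in\RR$. By Lemma \ref{L:sub}, \eqref{E:minor} and
linear programming duality,
\[
 \sup_{\phi\in\calS}\min_k\big(S_k(\phi)-sk\big)
 =\min_F\Big(\sum_{y,x}F(y,x)V(y,x)-s\sum_{x\in B_{p+1}}F^\flat(x)\Big).
\]
Here $F$ runs over the nonnegative flows on the complete directed graph on $B$ whose net
inflow $F^\flat$ lies in the convex hull of the vectors $1_I-1_J$ with
$\det\p_{IJ}\ne0$.

The sets $I\cup(B_p\setminus J)$ with $\det\p_{IJ}\ne0$ are the bases of the column
matroid of the matrix $(\p\,|\,\mathrm{Id})$ with rows indexed by $B_p$. So this convex
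hull is an integer translate of a matroid base polytope. The theorem of Edmonds and Giles
\cite{EG} says that the nonnegative flows with net inflow in such a polytope form an
integral polyhedron. Thus the minimum is attained at an integral flow. This flow is a sum
of cycles and of paths from $J$ to $I$. Since $V$ is nonnegative and satisfies the
triangle inequality, the minimum equals $\min_k(A_k-sk)$.

The sequence $S_k(\phi)$ is convex in $k$. Therefore
\[
 W_k=\sup_\phi\sup_s\Big(sk+\min_i\big(S_i(\phi)-si\big)\Big)
 =\sup_s\Big(sk+\min_i(A_i-si)\Big),
\]
which is the assertion. \qed

\section{The reduced resolvent near a regular point}

In this section we describe the kernel of $G$ at two nearby points where $X\ne0$. This is
the only place where a WKB expansion is used.

\begin{Lem}\label{L:green}
Every point of $M\setminus B$ has a coordinate neighborhood $U$ such that, as
$t\to+\infty$ and $z\to0$,
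\begin{equation}\label{E:green}
 G(q,q')=t^{(n-1)/2}e^{-tV_0(q,q')}\big(\mathfrak a(q,q')+o(1)\big)
\end{equation}
locally uniformly off the diagonal of $U\times U$. Here $\mathfrak a$ is continuous and
invertible, and $V_0$ is smooth. The map $q\mapsto\p_{q'}V_0(q,q')$ has rank at least
$n-1$, and
\begin{equation}\label{E:V0}
 V_0(q,q+e)=\tfrac12\big(|X(q)||e|-\langle X(q),e\rangle\big)+O(|e|^2).
\end{equation}
\end{Lem}
\begin{proof}
For a small fixed $T_0>0$, write
\begin{equation}\label{E:split}
 G=\int_0^{T_0}e^{-T(P-z)}dT-\int_0^{T_0}e^{-T(P-z)}\Pi\,dT+e^{-T_0(P-z)}G .
\end{equation}

We first discard the last two terms. Fix $\phi\in\calS$ and a cutoff $0\le\chi\le1$ which
vanishes near $B$ and equals $1$ on a neighborhood $U_1$ of the given point. If $\eps>0$
is small, all the weights $\phi+s\chi$, $|s|\le\eps$, lie in $\calS$. By Proposition
\ref{P:harm}(3), they define uniformly equivalent norms on $E^\bullet$. Hence
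$\|1_{U_1}w\|_\phi\le Ce^{-\eps t}\|w\|_\phi$ for $w\in E^\bullet$.

If $w$ is supported in $U_1$, then $\|Gw\|_{\phi+\eps\chi}\le Ce^{-\eps t}\|w\|_\phi$. Set
$\phi_T=\phi+\eps(1-T/T_0)\chi$. For small $\eps$ we have
$-\p_T\phi_T+H(d\phi_T)\le0$. By \eqref{E:energy} and Gronwall's inequality, $e^{-T_0P}$
is uniformly bounded from $\|\cdot\|_{\phi+\eps\chi}$ to $\|\cdot\|_\phi$.

So the last two terms of \eqref{E:split}, restricted to $U_1\times U_1$, have $\phi$-norm
$O(e^{-\eps t})$. Their weighted kernels have polynomially bounded derivatives, by
parabolic regularity, and are therefore pointwise $O(e^{-ct})$ on compact subsets. If $U$
is so small that $V_0$ and the oscillation of $\phi$ are less than $c/3$ on it, these
terms do not contribute to \eqref{E:green}.

Next, $e^{-TP}=\exp(-\tau\Delta+L_{TX})$ with $\tau=T/t$. This is a heat operator with
small diffusion $\tau$ and small drift $TX$. The standard WKB construction (cf.\
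\cite{Ki}) gives, near the diagonal and uniformly for $0<T\le T_0$,
\[
 e^{-TP}(q,q')=(4\pi\tau)^{-n/2}e^{-tS_T(q,q')}\big(\mathfrak a_T(q,q')+O(\tau)\big).
\]
Here $S_T$ is the minimum of $\frac14\int_0^T|\dot\gamma-X|^2$ over the paths from $q$ to
$q'$. The function $TS_T$ is smooth, and
\[
 TS_T(q,q+e)=\tfrac14|e-TX(q)|^2+O\big((|e|+T)^3\big).
\]
Since the principal symbol is scalar, the construction is the same on forms as on
functions. The amplitude $\mathfrak a_T$ solves a linear transport equation with the
identity as initial value, so it is invertible. The remainder is estimated by Duhamel's
formula and Kato's inequality, which dominates $e^{-TP}$ by a constant times the scalar
semigroup.

Put $e=se_0$ with $|e_0|=1$, and $T=sT'$. As $s\to0$, the function $S_T/s$ converges
smoothly to $|e_0-T'X|^2/4T'$. The limit has a unique minimum in $T'$, at $T'=1/|X|$. It
is nondegenerate, with value $\frac12(|X|-\langle X,e_0\rangle)$. Also $S_T/s$ is large
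when $T'$ is small or large. Laplace's method in $T$ now gives \eqref{E:green} and
\eqref{E:V0}, with $V_0=\min_TS_T$. The assertion on the rank follows from the smooth
convergence, since the Hessian of $|e|$ has rank $n-1$.
\end{proof}

\section{Logarithmic derivatives of the resolvent}\label{S:gen}

In this section we construct the exceptional sets. The rest of the paper is
deterministic.

\subsection{Columns and rows}
Write $(Rw)(a)=\int_MR(a,q)\wedge w(q)$. A \emph{column with pole $o$} is the
$(p+1)$-form $u$ obtained by taking one coordinate of $R(\cdot,o)$ in the second variable.
A \emph{row with pole $a$} is the $(n-p)$-form $v$ obtained by taking one coordinate of
$R(a,\cdot)$ in the first variable. Coordinates refer to the charts $U_\alpha$. Since
$dR=Rd=0$, off the poles we have
\[
 du=0,\quad(P-z)u=0,\qquad dv=0,\quad(P'-z)v=0 .
\]

Let $\p_Y$ denote the derivative with respect to $X$ in the direction $Y$, for fixed $t$
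and $z$. We extend it linearly to complex $Y$. Then $\p_YR=R\,\iota_YR$. If $Y$ vanishes
near the poles, this gives
\begin{equation}\label{E:var}
 \p_Yu=(P-z)^{-1}L_Yu,\qquad \p_Yv=-(P'-z)^{-1}L_Yv .
\end{equation}
The entry $F$ of $R(a,o)$ which is common to $u$ and $v$ satisfies
\begin{equation}\label{E:var2}
 \p_YF=\int_Mv\wedge\iota_Yu .
\end{equation}

\subsection{Observables}
Fix points $q_1,q_2,\dots$ such that $q_1,\dots,q_i$ is $Ci^{-1/n}$-dense in $M$ for every
$i$. We call $q_1,\dots,q_i$ the \emph{points of height $i$}. For an integer matrix
$\Gamma:\Lambda^{p+1}\CC^n\to\Lambda^p\CC^n$, define a function $Q_\Gamma$ in a chart by
\[
 v\wedge\Gamma u=Q_\Gamma\,dq^1\wedge\dots\wedge dq^n .
\]
An \emph{observable of height $i$} is an entry of $R(a,o)$ or a value $Q_\Gamma(q)$, where
$a,o,q$ are points of height $i$ at mutual distances at least $1/t$. We regard it as a
function of $X$.

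A vector field $Y$ has \emph{frequency at most $K$}, where $K\ge1$, if it is compactly
supported in some $U_\alpha$ and $|\p^\beta Y|\le K^{|\beta|+1}(\beta!)^2$ for all
multi-indices $\beta$. From now on all cutoff functions are of Gevrey class $2$.

\begin{Prop}\label{P:gen}
For almost every $X\in\calG$ there is a set $\calN$ of finite measure with the following
property. Fix $p,\kappa,j_0$ and $\Gamma$. For all large admissible $t\notin\calN$, all
observables $F$ of height $i$ and all $Y$ of frequency at most $K$,
\begin{equation}\label{E:gen}
 |\p_YF|\le e^{C\log^2(tiK)}\big(|F|+e^{-t^2/2}\big),
\end{equation}
where $C$ does not depend on $i$ or $K$.
\end{Prop}
\begin{proof}
Fix $X_0$. The set $\calG\cap(X_0+\operatorname{supp}\mu)$ is a countable union of compact
sets on which Proposition \ref{P:harm} is uniform. We work on one such set $\mathcal K$,
and fix $p,\kappa,j_0,\Gamma$.

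Fix $t$, $F$, an index $j$, and all the random variables except $s=\omega_j$. Call $s$
\emph{good} if the corresponding field lies in $\mathcal K$ and $t$ is admissible for it.
Let $s_0$ be good and set $\varrho=t^{-2}$. By \eqref{E:delta}, the resolvent bound of
Proposition \ref{P:harm} persists for complex $s$ with $|s-s_0|<4\varrho$, uniformly in
$j$. On this disc
\[
 D(s)=\det\big((P-z)|E^\bullet\big)
\]
is holomorphic and bounded, and so is $D(s)(P-z)^{-1}$ in the $\phi$-norm. Hence $D^2F$ is
holomorphic and bounded by $e^{Ct}$. At good points $|D|\ge e^{-Ct}$. In particular,
Cauchy's inequality gives
\begin{equation}\label{E:crude}
 |F|+|\p F/\p\omega_j|\le e^{Ct}\qquad\text{at good points.}
\end{equation}

Let $g$ be either $D$ or $D^2F$. If $|g|\le e^{-t^2}$ on $|s-s_0|\le2\varrho$, then
$|g'|\le\varrho^{-1}e^{-t^2}$ on $|s-s_0|\le\varrho$. Otherwise Jensen's formula shows that
$g$ has $O(t^2)$ zeros $s_l$ in $|s-s_0|\le3\varrho$, and the Borel--Carath\'eodory
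inequality gives
\[
 \frac{g'(s)}{g(s)}=\sum_l\frac1{s-s_l}+O(t^2/\varrho),\qquad |s-s_0|\le\varrho .
\]
The good points are covered by $O(1/\varrho)$ such discs. Discard the $s$ within distance
$(tij)^{-10}$ of one of the zeros. At the remaining good points,
\begin{equation}\label{E:one}
 |\p F/\p\omega_j|\le(tij)^{13}\big(|F|+e^{-t^2/2}\big)
\end{equation}
if $t$ is large. The discarded set has measure $O(t^4(tij)^{-10})$.

There are $O(i^3)$ observables of height $i$. Sum over them and over $i$ and $j$. We find
that the probability that $X\in\mathcal K$, that $t$ is admissible and that some
inequality \eqref{E:one} fails is $O(t^{-2})$. By Fubini's theorem, for almost every
$X\in\mathcal K$ the set of such $t$ has finite measure. There are countably many choices
of $(p,\kappa,j_0,\Gamma)$. Remove a bounded part from each of the corresponding sets, so
that their measures become summable, and let $\calN$ be the union.

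Finally, let $Y$ have frequency at most $K$. Its Fourier series gives $Y=\sum y_jY_j$,
where
\[
 |y_j|\le CK\exp\big(-c(|\nu_j|/K)^{1/2}\big)
\]
and $\nu_j$ is the wave vector of $Y_j$. Note that $j\le C(1+|\nu_j|)^n$ and
$\p_{Y_j}F=e^{(\log j)^2}\p F/\p\omega_j$. Use \eqref{E:one} for $|\nu_j|\le(tK)^6$. By
\eqref{E:crude}, the other terms contribute less than $e^{-t^2}$. This proves
\eqref{E:gen}.
\end{proof}

\section{The exponential rate of a column}\label{S:rate}

From now on $X$ and $\calN$ are as in Proposition \ref{P:gen}, and $t\to+\infty$ along a
sequence of admissible values outside $\calN$. We pass to subsequences freely. Poles are
always points of height $t^C$, and they converge.

\subsection{The rate function}\label{SS:rate}
Let $u=u_t$ be a column whose pole tends to $o$. We may assume that
$t^{-1}\log\sup_O|u|$ converges in $[-\infty,C]$ for every $O$ in a countable base of
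relatively compact open subsets of $M\setminus\{o\}$. Let $h_u(q)$ be the infimum of these
limits over $O\ni q$. The function $h_u$ is upper semicontinuous, and it does not change
on passing to a subsequence. Moreover,
\[
 \limsup t^{-1}\log|u(q_t)|\le h_u(q)\qquad\text{whenever } q_t\to q\ne o,
\]
and for some sequence $q_t\to q$ the limit exists and equals $h_u(q)$. We define $h_v$ for
a row $v$ in the same way. Everything in this section applies to rows, with $X$ replaced
by $-X$.

Suppose that $h_u(b)>-\infty$, and take a small closed ball of radius $\sigma$ about $b$.
Let $b_t$ maximize $|u(q)|e^{-Lt\dist(q,b)}$ on this ball. If the constant $L$ is large,
then $\dist(b_t,b)\le\sigma/2$, and on the ball
\begin{equation}\label{E:peak}
 |u(b_t)|\ge e^{t(h_u(b)-o(1))},\qquad |u(q)|\le|u(b_t)|\,e^{Lt\dist(q,b_t)} .
\end{equation}
By elliptic estimates we may assume that $b_t\to b'$ and that, in coordinates,
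\begin{equation}\label{E:blow}
 u(b_t+y/t)/|u(b_t)|\longrightarrow u_\infty(y)\quad\text{in } C^\infty_{loc}(\RR^n).
\end{equation}
Here $|u_\infty(0)|=1$. The limit solves an elliptic equation with constant coefficients,
so it is real analytic.

\begin{Lem}\label{L:prop}
Let $U$ be as in Lemma \ref{L:green}. Let $b\in U\setminus\{o\}$ satisfy $h_u(b)>-\infty$,
let $O$ be a ball with closure in $U\setminus\{b,o\}$, and let $\eps>0$. Along a
subsequence, there is a fixed ball $O'\subset O$ such that
\[
 |u(q)|\ge\exp t\big(h_u(b)-V_0(q,b)-\eps\big)
\]
at all points $q\in O'$ of height $t^{10n}$.
\end{Lem}
\begin{proof}
Choose $b_t$ as above, with $\sigma$ small. Let $Y$ be a compactly supported vector field
on $\RR^n$ of Gevrey class $2$. The field $Y^t(q)=Y(t(q-b_t))$ has frequency at most $Ct$.
Set $\eta(q)=\p_{q'}V_0(q,b')$. Since $L_{Y^t}u=d\,\iota_{Y^t}u$, formulae \eqref{E:green}
and \eqref{E:blow} and an integration by parts give, uniformly for $q\in O$,
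\begin{equation}\label{E:far}
 (GL_{Y^t}u)(q)=c\,|u(b_t)|\,t^{(1-n)/2}e^{-tV_0(q,b_t)}
 \big(\mathfrak a(q,b')\Phi_Y(q)+o(1)\big),
\end{equation}
where
\[
 \Phi_Y(q)=\eta(q)\wedge\int_{\RR^n}e^{-\eta(q)\cdot y}\,\iota_{Y(y)}u_\infty(y)\,dy .
\]

We claim that the linear map $Y\mapsto\Phi_Y|_O$ has infinite rank. Otherwise its kernel
function has finite rank, so the components of the functions
\begin{equation}\label{E:exp}
 y\mapsto e^{-\eta(q)\cdot y}\,\eta(q)\wedge\iota_{\p_l}u_\infty(y),
 \qquad q\in O,\ 1\le l\le n,
\end{equation}
span a finite dimensional space.

If $\eta\ne0$ and $w\ne0$ has positive degree, then $\eta\wedge\iota_Zw\ne0$ for some
vector $Z$. To see this, complete $\eta$ to a basis and write $w=\eta\wedge w_1+w_2$, where
$w_1,w_2$ do not contain $\eta$. If $w_1\ne0$, take $Z$ dual to $\eta$. If $w_1=0$, take
any $Z$ with $\iota_Zw_2\ne0$.

So, for $\eta(q)\ne0$, some component in \eqref{E:exp} is $e^{-\eta(q)\cdot y}$ times a
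nonzero linear combination of the components of $u_\infty$. Hence all these exponentials
lie in one finitely generated field of meromorphic germs over $\CC$. But $\eta$ takes
uncountably many values on $O$, since $n\ge2$, and exponentials with rationally
independent exponents are algebraically independent. This contradiction proves the claim.

Choose a space of dimension $m+1$ of fields $Y$ on which $Y\mapsto\Phi_Y|_O$ is injective.
For each $t$ it contains a unit vector $Y$ with $\Pi L_{Y^t}u=0$. For this vector,
\eqref{E:var} gives $\p_{Y^t}u=GL_{Y^t}u$. Along a subsequence these unit vectors converge
to some $Y_\infty$, and $|\Phi_{Y_\infty}|\ge c$ on a ball $O'\subset O$. By \eqref{E:far}
and \eqref{E:peak},
\[
 |\p_{Y^t}u(q)|\ge\exp t\big(h_u(b)-V_0(q,b')-o(1)\big),\qquad q\in O'.
\]
By \eqref{E:gen}, the same bound holds for $|u(q)|$ at the points of height $t^{10n}$.
Since $\sigma$ is small, we may replace $b'$ by $b$ at the cost of $\eps$.
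\end{proof}

\begin{Prop}\label{P:rate}
Either $h_u\equiv-\infty$, or $h_u$ is the restriction to $M\setminus\{o\}$ of a
subsolution.
\end{Prop}
\begin{proof}
Let $O$ shrink to a point $q$ in Lemma \ref{L:prop}, and use upper semicontinuity. We get
\begin{equation}\label{E:harn}
 h_u(q)\ge h_u(b)-V_0(q,b)\qquad\text{for distinct } q,b\in U\setminus\{o\}.
\end{equation}
The set $M'=M\setminus(B\cup\{o\})$ is connected. So $h_u$ is either identically $-\infty$
or locally Lipschitz on $M'$. The main term of \eqref{E:V0} is the support function of the
ball $\{H\le0\}$. In the second case \eqref{E:harn} therefore gives $H(dh_u)\le0$ almost
everywhere, and $h_u|_{M'}$ extends to a subsolution $h$ on $M$. In the first case set
$h\equiv-\infty$.

It remains to show that $h_u(x)=h(x)$ for $x\in B\setminus\{o\}$. Upper semicontinuity
gives $h_u(x)\ge h(x)$. For the converse we use the Carleman estimate
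\[
 \|e^{t\psi}w\|_{L^2}\le C\|e^{t\psi}(P-z)w\|_{L^2},
\]
which holds for $w$ supported in a fixed small ball about $x$. Here $\psi$ is a large
multiple of a weight satisfying H\"ormander's subellipticity condition for the Laplacian;
see \cite[Section 3]{LL}. Taking a large multiple makes the drift a $C^1$-small
perturbation of the principal symbol, and the matrix terms are of lower order. Apply the
estimate to $u$ times a cutoff at scale $s$. We obtain
\[
 h_u(x)\le\max_{s/3\le\dist(q,x)\le s}h(q)+Cs .
\]
Now let $s\to0$.
\end{proof}

We keep the notation $h_u$, $h_v$ for the extensions to $M$.

\section{The triangle inequality}\label{S:tri}

The main result of this section is the following.

\begin{Prop}\label{P:tri}
Let $u$ be a column and $v$ a row, whose poles tend to distinct points $o$ and $a$. Then
\[
 h_u(b)+h_v(b)\le h_u(a)\qquad\text{for all } b\in M .
\]
\end{Prop}

Formulae \eqref{E:var2} and \eqref{E:gen} control the products $v\wedge\iota_Yu$. For
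forms of intermediate degree these products can vanish although $u$ and $v$ do not. We
shall show that all the other products $v\wedge\Gamma u$ are controlled too.

Suppose that the inequality fails. By Proposition \ref{P:rate}, $h_u$ and $h_v$ are then
continuous, and the inequality fails by a fixed amount on a small ball away from
$B\cup\{o,a\}$.

\subsection{A ball where both forms are large}\label{SS:ball}
By Lemma \ref{L:prop}, there is a smaller ball in which $t^{-1}\log|v|$ is as close as we
wish to $h_v$ at all points of height $t^{10n}$. In this ball choose $b_t$ as in
\eqref{E:peak} and \eqref{E:blow}. Then $|u|=(1+o(1))|u(b_t)|$ within distance $t^{-2}$ of
$b_t$.

Start at a point of height $t^{10n}$ nearest to $b_t$. As long as there is a point within
distance $t^{-4}$ at which $|v|$ is more than twice as large, move to it. Since
$e^{-Ct}\le|v|\le e^{Ct}$ at these points, the process stops after $O(t)$ steps, at a
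point $c_t$. Let $D$ be the ball of radius $t^{-4}$ about $c_t$, and set
$\Theta=|u(c_t)||v(c_t)|$. For some $\eps>0$,
\begin{equation}\label{E:Theta}
 \sup_D|u|\le2|u(c_t)|,\qquad\sup_D|v|\le2|v(c_t)|,\qquad
 \Theta\ge e^{t(h_u(a)+\eps)} .
\end{equation}
On the concentric ball $\frac12D$, each derivative of $u/|u(c_t)|$ and of $v/|v(c_t)|$ is
bounded by a power of $t$.

Call an integer matrix $\Gamma$ \emph{negligible} if there are
$\gamma,\theta\in(0,\frac12)$ such that, for large $t$,
\[
 \sup_{\theta D}|Q_\Gamma|\le\Theta\exp(-t^\gamma).
\]
Negligible matrices form an additive group.

\begin{Lem}\label{L:neg1}
The contractions $\iota_{\p_l}$ are negligible.
\end{Lem}
\begin{proof}
Let $K=\exp(t^{1/4})$ and $q_0\in\frac14D$. Set $Y=K^n\chi(K(q-q_0))\,\p_l$, where $\chi$
is a cutoff with integral $1$. The entry $F$ in \eqref{E:var2} satisfies
$|F|\le e^{t(h_u(a)+o(1))}$. By \eqref{E:gen} and \eqref{E:Theta},
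\[
 \Big|\int v\wedge\iota_Yu\Big|\le\Theta e^{-\eps t/2}.
\]
Up to the sign given by the orientation, this integral differs from
$Q_{\iota_{\p_l}}(q_0)$ by $O(t^CK^{-1}\Theta)$.
\end{proof}

The operators $A=dq^s\wedge\iota_{\p_l}$ are derivations of the exterior algebra. They
represent the elementary matrices of $\mathfrak{gl}_n$.

\begin{Lem}\label{L:neg2}
If $\Gamma$ is negligible and $A=dq^s\wedge\iota_{\p_l}$, then $A\Gamma+\Gamma A$ is
negligible.
\end{Lem}
\begin{proof}
Let $\gamma,\theta$ correspond to $\Gamma$, and set $K=\exp(t^{\gamma/4})$. Let $\chi$ be a
cutoff supported in $\theta D$ and equal to $1$ on $\frac\theta2D$. Consider
\[
 Y=\chi\sum_{j=1}^{2m+1}y_j\,e^{\sqrt{-1}\,jKq^s}\,\p_l,\qquad\max_j|y_j|=1 .
\]
It has frequency at most $CK$. Choose the $y_j$ so that $\Pi L_Yu=0$ and $\Pi'L_Yv=0$.
These are at most $2m$ linear conditions. Then $\p_Yu=GL_Yu$, and similarly for $v$.

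On the $j$-th mode, the leading term of $L_Y$ is
$\sqrt{-1}\,jK\chi y_je^{\sqrt{-1}\,jKq^s}A$, and the leading term of $P$ is multiplication
by $t^{-1}j^2K^2g^{ss}$, where $g^{ss}=|dq^s|^2$. Solve $(P-z)w=L_Yu$ by successive division
by the latter. Each step gains a factor $t^CK^{-1}$. So, for any $N$, we obtain a form $w$
supported in $\theta D$ which solves the equation up to $O(K^{-N}|u(c_t)|)$ in $C^N$.
Integration by parts shows that the weighted norm of $\Pi w$ is as small. The weight
$e^{t\phi}$ is constant on $D$ up to a bounded factor, and $G$ is polynomially bounded on
weighted Sobolev spaces. Hence $\p_Yu=w+O(K^{-2}|u(c_t)|)$ on $D$.

The same argument applies to $v$, with the opposite sign. On $\frac\theta2D$ we get
\begin{align*}
 \p_Yu&=\tau Au+O(t^CK^{-2}|u(c_t)|),\\
 \p_Yv&=-\tau Av+O(t^CK^{-2}|v(c_t)|),
\end{align*}
where
\[
 \tau=\frac{\sqrt{-1}\,t}{Kg^{ss}}\sum_j\frac{y_j}j\,e^{\sqrt{-1}\,jKq^s}.
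\]
The derivation $A$ acts on $n$-forms by its trace, which is $1$ if $s=l$ and $0$ otherwise.
Therefore
\[
 \p_YQ_\Gamma=\tau\,Q_{\Gamma'}+O(t^CK^{-2}\Theta),\qquad
 \Gamma'=A\Gamma+\Gamma A-(\Tr A)\Gamma .
\]

At the points of $\frac\theta2D$ of height $K^{2n}$, \eqref{E:gen} gives
\[
 |\p_YQ_\Gamma|\le\Theta\exp(Ct^{\gamma/2}-t^\gamma).
\]
These points are $CK^{-2}$-dense. Within distance $C/K$ of any point of $\frac\theta4D$,
there is one of them at which $|\tau|\ge ct/K$. At this point
$Q_{\Gamma'}=O(t^CK^{-1}\Theta)$. As $\nabla Q_{\Gamma'}=O(t^C\Theta)$, the same bound holds
on all of $\frac\theta4D$. So $\Gamma'$ is negligible, and hence so is $A\Gamma+\Gamma A$.
\end{proof}

\subsection{Proof of Proposition \ref{P:tri}}
Let $\mathcal L$ be the complex span of the negligible matrices. By Lemmas \ref{L:neg1} and
\ref{L:neg2}, it is nonzero and invariant under the maps $T_A(\Gamma)=A\Gamma+\Gamma A$,
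$A\in\mathfrak{gl}_n$. We have
\[
 [T_A,T_{A'}](\Gamma)=[A,A']\Gamma-\Gamma[A,A'] .
\]
Comparing with $T_{[A,A']}$, we see that $\mathcal L$ is invariant under left and right
multiplication by $\mathfrak{sl}_n$ separately. The exterior powers are irreducible
representations of $\mathfrak{sl}_n$. So $\mathcal L$ is the space of all maps
$\Lambda^{p+1}\CC^n\to\Lambda^p\CC^n$. Every product of a coordinate of $u(c_t)$ and a
coordinate of $v(c_t)$ is therefore $o(\Theta)$. This contradicts the definition of
$\Theta$. \qed

\section{Proof of Proposition \ref{P:reduce} and Theorem \ref{T:main}}

\begin{Lem}\label{L:loc}
Let $\phi\in\calS$. Along a subsequence, there are points $a_t\to a\in B_{p+1}$ and
$b_t\to b\in B_p$ of height $t^C$ such that
\[
 \|R\,\Pi\|_\phi\le t^C\Big(1+e^{t(\phi(b_t)-\phi(a_t))}|R(a_t,b_t)|\Big).
\]
\end{Lem}
\begin{proof}
The kernel of $R\,\Pi$ lies in the tensor product of $E^{p+1}$ with the image of $\Pi'$ in
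degree $n-p$. Let $k$ be the weighted kernel. Then $\|R\,\Pi\|_\phi\le\|k\|_{L^2}$ and
$\|k\|_{C^1}\le t^C\|k\|_{L^2}$. By Proposition \ref{P:harm}(3), at least half of the $L^2$
norm of $k$ is carried by a shrinking neighborhood of $B_{p+1}\times B_p$. So
$|k(a_t,b_t)|\ge c\|k\|_{L^2}$ for suitable points of height $t^C$. Since $a\ne b$, the
weighted kernel of $R-R\,\Pi=dG$ is $O(t^C)$ at $(a_t,b_t)$.
\end{proof}

\subsection{Proof of Proposition \ref{P:reduce}}
Take $\calN$ from Proposition \ref{P:gen}, and fix $\phi_0\in\calS$. If
$\|R\,\Pi\|_{\phi_0}\le e^{\eps t}$ along a subsequence, there is nothing to prove.
Otherwise Lemma \ref{L:loc} provides a column $u$, whose pole tends to a point $o\in B_p$,
such that $h_u$ is finite at a point of $B_{p+1}$. By Proposition \ref{P:rate}, $h_u$ is a
subsolution. By Lemma \ref{L:sub}, there is $\phi\in\calS$ with $|\phi-h_u|<\eps/4$.

Apply Lemma \ref{L:loc} to this $\phi$. Choose a row $v$ with pole $a_t$ such that
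$|v(b_t)|\ge c|R(a_t,b_t)|$. The point $a\in B_{p+1}$ differs from both $o$ and $b$. So
Proposition \ref{P:tri} gives
\begin{align*}
 \limsup\frac1t\log|R(a_t,b_t)|&\le h_v(b)\le h_u(a)-h_u(b)\\
 &\le\phi(a)-\phi(b)+\eps/2 .
\end{align*}
Hence $\|R\,\Pi\|_\phi\le e^{\eps t}$ for large $t$. \qed

\subsection{Proof of Theorem \ref{T:main}}
Fix $p$ and write $r=r_p$. Take any sequence $t\to+\infty$ outside $\calN$ along which the
limits
\[
 e_i=\lim-\frac1t\log|\lambda_i(t)|\in[0,+\infty],\qquad e_1\le\dots\le e_r,
\]
exist. It suffices to show that $e_1+\dots+e_k=W_k$ for all $k$. Proposition \ref{P:upper}
gives $e_1+\dots+e_k\ge W_k$.

Fix a rational $\kappa>0$ and $\eps>0$. Along a subsequence, all $t$ are admissible for the
same $j_0$. Let $\phi$ be given by Proposition \ref{P:reduce}, and use the norm
$\|\cdot\|_\phi$. Denote by $Z$ the restriction of $(P-z)^{-1}$ to $dE^p$, and by $d_E$ the
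map $d:E^p\to dE^p$. Then $\|Zd_E\|\le e^{\eps t}$. By \eqref{E:fact},
\[
 zZ=Zd_E\,\Pi\delta-1,
\]
so $\|zZ\|\le Ce^{\eps t}$. Hence
\[
 \|Z(d_Ed_E^*+z^2)Z^*\|\le Ce^{2\eps t}.
\]
Taking determinants, we get
\[
 \prod_{i=1}^r\max(\sigma_i,z)\le Ce^{r\eps t}\prod_{i=1}^r|\lambda_i-z|
 \le Ce^{r\eps t}\prod_{i=1}^r\max(|\lambda_i|,z).
\]
By Lemma \ref{L:sing}, it follows that, for every $k$,
\[
 \sum_{i=1}^r\min(e_i,\kappa)\le\sum_{i=1}^r\min(\ell_i(\phi),\kappa)+r\eps
 \le W_k+(r-k)\kappa+r\eps .
\]
The outer terms do not depend on $\phi$ or on the subsequence. Letting $\eps\to0$ and using
continuity in $\kappa$, we obtain
\[
 \sum_{i=1}^r\min(e_i,\kappa)\le W_k+(r-k)\kappa\qquad\text{for all real }\kappa\ge0 .
\]
The case $k=r$ shows that all the $e_i$ are finite. For general $k$, take $\kappa=e_k$. This
gives $e_1+\dots+e_k\le W_k$, and \eqref{E:main} follows.

In particular, no $\lambda^p_i(t)$ vanishes for large $t\notin\calN$. So $d$ is zero on the
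generalized kernel of $P_t$, which is therefore isomorphic to $H^\bullet(M)$. \qed

\end{document}
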